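\documentclass{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\genA}{\mathcal{A}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\allowdisplaybreaks

\begin{document}

\title{Uniqueness for Measure-Valued Diffusions with Interactive Branching and Resampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Fleming--Viot processes and superprocesses in which the resampling or branching rate of an individual depends on its location and on the current state of the whole population. We prove uniqueness for the martingale problem when this rate is positive and twice continuously differentiable in the measure, with no smallness assumption. The proof rests on an energy estimate in a weighted Sobolev norm of infinite order.
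\end{abstract}

\maketitle

\section{Introduction}

Superprocesses and Fleming--Viot processes are the standard continuum models of a large population whose members move and reproduce at random. They are specified by martingale problems. In the classical models, uniqueness comes from a log-Laplace equation or from a closed system of moment equations. Both are lost when the reproduction rate responds to the population $X_t$, for example when an individual at $x$ branches at a rate $f(\int k(x-y)X_t(dy))$ determined by the local crowding. Particle approximations remain tight, and their limit points solve the expected martingale problem (M\'el\'eard and Roelly, 1993). Whether that problem has only one solution is a long-standing question; see Perkins (2002, Chapter V) and Athreya, Barlow, Bass and Perkins (2002). Without an answer, one knows neither that the particle systems converge nor that their limits are Markov.

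This paper proves uniqueness for rates of class $C^2$ in the measure. The rate may be far from constant, and it need only be continuous in space. The state space of an individual is any compact metric space, and the motion is a fixed Feller process whose generator has an algebra as a core. We also treat super-Brownian motion in $\R^d$, in every dimension, started from a compactly supported measure.

The difficulty is that the noise coefficient is a square root that vanishes wherever there is no mass. Spiliopoulos, Sirignano and Giesecke (2014) face a square-root degeneracy when they prove uniqueness for the linear fluctuation equation of a credit risk model. Using spaces of Purtukhia and of Gy\"ongy and Krylov, they integrate the $k$-th derivative of a test function against a weight that depends on $k$. They then check, term by term, that the dissipation supplied by the second-order operator absorbs everything of top order. Like them, we rely on an energy estimate. Ours is for functions of a measure $\mu$, and its norm resembles theirs, with $\mu^{\otimes k}$ as the weight of the $k$-th derivative. The mechanism is visible for Feller's operator $L=x\partial_x^2$. Writing $u_k=\partial_x^ku$, we have
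\begin{equation}\label{E:model}
L(x^ku_k^2)-2x^ku_k(Lu)_k=2x^{k+1}u_{k+1}^2+2kx^ku_ku_{k+1}+k(k-1)x^{k-1}u_k^2 .
\end{equation}
For functions of a measure, the middle term involves $u_{k+1}$ on a diagonal, and its two neighbors do not control it. It is controlled instead by the first term at order $k-1$ together with the last term at order $k+1$. The estimate therefore closes only after summation over all orders. The interaction adds a term of the same size with an arbitrarily large coefficient. We make this term small by replacing the $L^2(\mu)$ norm with a conditional variance that discounts slowly varying functions.

Earlier uniqueness results restrict the interaction in one of several ways. An interactive growth rate is removed by the Girsanov theorem of Dawson (1978). Perkins (1992) and Donnelly and Kurtz (1999) allow interactive motion, with a branching rate that does not depend on location. Perkins (1995) allows interactive branching under a structural condition on the evolution of the rate along ancestral paths. The closest result to ours is that of Dawson and March (1995). They treat state-dependent resampling by a perturbation argument, which requires the rate to be very smooth in the measure and close to a constant in a strong norm. We know of no earlier theorem covering the crowding example above for general smooth $f$ and $k$.

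Other work exploits a special state space. Athreya et al.\ (2002) and Bass and Perkins (2003, 2004) consider finitely or countably many sites, and Ji, Xiong and Yang (2023) consider a class of rates on the line. Ethier (1976) proves uniqueness on the simplex by estimating derivatives of the backward equation. Applying the maximum principle to a sum of squared derivatives is Bernstein's classical method.

Section \ref{S:Model} introduces the model, and Section \ref{S:Known} collects standard facts. The results are stated in Section \ref{S:Main}. Section \ref{S:Branching} reduces branching to resampling. The main theorem is proved in Section \ref{S:Proof} from estimates obtained in Sections \ref{S:Norm}--\ref{S:Solve} and in the appendix.

\section{Model and Assumptions}\label{S:Model}

Let $S$ be a compact metric space. Write $\PP$ for the probability measures and $\MM(S)$ for the finite measures on $S$, with the weak topology, and put $\mu(f)=\int f\,d\mu$.

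\begin{condition}\label{A:motion}
The operator $A$ generates a strongly continuous Markov semigroup $(P_t)$ on $C(S)$. It has a core $\CC$ that is an algebra containing the constants.
\end{condition}

Examples are bounded Markov generators, diffusions with smooth coefficients on a closed manifold, and L\'evy processes on the one-point compactification of $\R^d$.

A \emph{kernel} is a continuous function $\gamma(\mu;x,y)$ on $\PP\times S^2$ that is symmetric in $(x,y)$. We often suppress $\mu$. Set
\[
\bar\gamma(x)=\int\gamma(x,y)\mu(dy),\qquad
\EE^\gamma_\mu(f,g)=\frac12\iint\gamma(x,y)(f(x)-f(y))(g(x)-g(y))\mu(dx)\mu(dy).
\]
Thus $\EE^\gamma_\mu(f,g)=\mu(\bar\gamma fg)-\iint\gamma(x,y)f(x)g(y)\mu(dx)\mu(dy)$. For any bilinear form we abbreviate the argument $(f,f)$ to $(f)$.

\begin{condition}\label{A:elliptic}
We have $\gamma\ge0$. There is $c_0>0$ such that $\bar\gamma\ge c_0$ and $\EE^\gamma_\mu(f)\ge c_0\Var_\mu(f)$ for all $\mu\in\PP$ and $f\in C(S)$.
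\end{condition}

Every strictly positive kernel satisfies this condition. Next, $DF$ is a \emph{derivative} of a function $F$ on $\PP$ or $\MM(S)$ if
\[
F(\nu)-F(\mu)=\int_0^1\!\!\int DF(\mu+s(\nu-\mu);z)\,(\nu-\mu)(dz)\,ds .
\]
We say that $F$ is $C^2$ if $F$, $DF$ and $D^2F=D(DF)$ exist and are jointly continuous in all their arguments, including any parameters in $S$.

\begin{condition}\label{A:smooth}
The kernel $\gamma$ is $C^2$.
\end{condition}

A continuous $\PP$-valued process $X$ solves the \emph{Fleming--Viot problem} if, for every $f\in\CC$, the following process is a martingale with the stated quadratic variation:
\begin{equation}\label{E:FV}
M_t(f)=X_t(f)-X_0(f)-\int_0^tX_s(Af)\,ds,\qquad \la M(f)\ra_t=2\int_0^t\EE^\gamma_{X_s}(f)\,ds.
\end{equation}
Given a branching rate $\beta(\mu,x)>0$ and a growth rate $b(\mu,x)$, a continuous $\MM(S)$-valued process solves the \emph{superprocess problem} if, for every $f\in\CC$, we have a local martingale
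\begin{equation}\label{E:DW}
M_t(f)=X_t(f)-X_0(f)-\int_0^tX_s\big(Af+b(X_s,\cdot)f\big)ds,\qquad \la M(f)\ra_t=2\int_0^tX_s\big(\beta(X_s,\cdot)f^2\big)ds.
\end{equation}

\section{Existence and the constant-rate case}\label{S:Known}

A \emph{cylinder function} is a smooth function of finitely many integrals $\mu(f_i)$ with $f_i\in\CC$. Let $\partial_{xy}$ denote differentiation in the direction $\delta_x-\delta_y$. On cylinder functions define
\[
L=\genA+Q_\gamma,\qquad \genA\Phi(\mu)=\frac{d}{ds}\Phi(\mu P_s)\Big|_{s=0},\qquad
Q_\gamma\Phi(\mu)=\frac12\iint\gamma(x,y)\,\partial_{xy}^2\Phi(\mu)\,\mu(dx)\mu(dy).
\]
By It\^o's formula, $\Phi(X_t)-\int_0^tL\Phi(X_s)ds$ is a martingale for every solution of \eqref{E:FV}.

If $\gamma\ge0$ and $\Phi$ attains its maximum over $\PP$ at $\mu$, then $L\Phi(\mu)\le0$. Indeed, $\genA\Phi(\mu)\le0$ because $\mu P_s\in\PP$. For $x,y$ in the support of $\mu$, perturb $\mu$ by small multiples, of either sign, of the difference of its normalized restrictions to balls around $x$ and $y$. Shrinking the balls gives $\partial_{xy}^2\Phi(\mu)\le0$. We refer to this property as the maximum principle.

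A \emph{polynomial} is a function $\hat p(\mu)=\int p\,d\mu^{\otimes n}$ on $\PP$, with coefficient $p\in C(S^n)$. It is a \emph{test polynomial} if $p$ lies in the algebraic tensor product $\CC^{\otimes n}$. Test polynomials are dense in $C(\PP)$.

We use three facts about a densely defined operator $L$ with $L1=0$ on the continuous functions on a compact metric space.
\begin{itemize}
\item[(F1)] If $L$ satisfies the maximum principle, its martingale problem has a c\`adl\`ag solution for every initial law (Ethier and Kurtz, 1986, Theorem 4.5.4).
\item[(F2)] If the initial law always determines the one-dimensional distributions of a solution, then solutions are unique in law and Markov (ibid., Theorem 4.4.2).
\item[(F3)] If the problem is well posed, its solution depends measurably on the initial point (ibid., Theorem 4.4.6). Hence a solution up to a bounded stopping time extends, by concatenation on a larger probability space, to a solution for all time (cf.\ Stroock and Varadhan, 1979, Theorem 6.1.2).
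\end{itemize}
Let $X$ be a c\`adl\`ag solution for our $L$ on test polynomials. Applying $L$ to $(\mu(f)-a)^2$ and then to $(\mu(f)-a)^4$ gives $\BE(X_t(f)-X_s(f))^4\le C_f(t-s)^2$. So $X$ is continuous and solves \eqref{E:FV}. The two martingale problems are therefore equivalent, and solutions exist.

Fix $T>0$. Let $\UU$ consist of the finite sums $\sum_i\alpha_i(t)u^i(\mu)$, where $\alpha_i\in C^1[0,T]$ and the $u^i$ are test polynomials. A \emph{source} is a function $\hat q(t,\mu)$ with $q\in C([0,T]\times S^n)$ for some $n$. The next lemma is a form of the moment duality of Dawson and Hochberg (1982).

\begin{lemma}\label{L:constant}
Let $\gamma\equiv c_0$, $q\in C([0,T]\times S^n)$ and $\eta>0$. There are $u\in\UU$ with $u(0)=0$ and $r\in C([0,T]\times S^n)$ with $\|r\|_\infty\le\eta$ such that $(\partial_t-L)u=\hat q+\hat r$.
\end{lemma}

\begin{proof}
On coefficients, $L$ acts as $A_n+B$. Here $A_n$ generates $P_t^{\otimes n}$ and $Bp=c_0\sum_{i\ne j}(p^{ij}-p)$, where $p^{ij}$ is $p$ with $z_i$ replaced by $z_j$. Since $B$ is bounded, $A_n+B$ generates a strongly continuous semigroup and has $\CC^{\otimes n}$ as a core. We may assume that $q$ is $C^1$ in time. Duhamel's formula then gives a solution of $\partial_tp=(A_n+B)p+q$, $p(0)=0$, that is $C^1$ in the supremum norm and continuous in the graph norm. Approximate $p$ by its Bernstein polynomials in $t$, and then approximate their coefficients by elements of the core.
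\end{proof}

\section{Main Result: Uniqueness Theorem}\label{S:Main}

\begin{theorem}\label{T:Main}
Assume Conditions \ref{A:motion}--\ref{A:smooth}. For every initial law, the Fleming--Viot problem \eqref{E:FV} has exactly one solution in law. This solution is a Feller process.
\end{theorem}

The corresponding statement for branching follows from it.

\begin{theorem}\label{T:Branching}
Let $b$ be bounded and measurable. The superprocess problem \eqref{E:DW} with $X_0=m$ has at most one solution in law in each of the following cases.
\begin{itemize}
\item[(a)] The space $S$ is compact, Condition \ref{A:motion} holds, $\beta$ is positive and $C^2$, and $m\in\MM(S)$.
\item[(b)] We have $S=\R^d$, $A=\frac12\Delta$ and $\CC=\R+C_c^\infty(\R^d)$. The rate $\beta$ is measurable, bounded away from zero, and $C^2$ on $\MM(B)\times B$ for every closed ball $B$. The measure $m$ has compact support.
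\end{itemize}
\end{theorem}

\begin{remark}
Theorem \ref{T:Branching} covers $\beta(\mu,x)=f(x,\int k(x,y)\mu(dy))$ whenever $k$ is bounded, continuous and vector-valued, $\inf f>0$, and $f$ and its first two derivatives in the second argument are continuous. Any tight sequence of particle systems whose limit points solve the problem therefore converges. We do not treat interactive motion, rates that are only H\"older continuous in the measure, or initial measures of unbounded support in case (b).
\end{remark}

\section{Interactive Branching}\label{S:Branching}

We deduce Theorem \ref{T:Branching} from Theorem \ref{T:Main}. Fix $\Lambda>2m(1)$ and let
\[
\sigma=T\wedge\inf\{t:X_t(1)\ge\Lambda/2\}.
\]
As $T$ and $\Lambda$ are arbitrary, it suffices to prove that the law of $X_{\cdot\wedge\sigma}$ is the same for all processes that solve \eqref{E:DW} up to $\sigma$.

We may take $b=0$ by the argument of Dawson (1978). Indeed, $M$ extends to a martingale measure, and $N_t=\int_0^{t\wedge\sigma}\int b/(2\beta)\,dM$ has bounded quadratic variation. Weighting by the stochastic exponential of $-N$ removes $b$. The inverse weight is the stochastic exponential of the integral of $b/(2\beta)$ against the new martingale measure, so the new law determines the old one.

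\subsection{Compact state space}
Add an isolated point $\dagger$ to $S$, at which there is no motion. For a probability measure $\mu$ on $S\cup\{\dagger\}$ with $\mu(\dagger)>0$, and for $x,y\in S$, put
\[
\gamma^0(x,y)=0,\qquad\gamma^0(x,\dagger)=\gamma^0(\dagger,x)=\frac{\beta(\Lambda\mu|_S,x)}{\Lambda\mu(\dagger)},\qquad\gamma^0(\dagger,\dagger)=1 .
\]
Then
\[
\EE_\mu^{\gamma^0}(f)=\Lambda^{-1}\int_S\beta\,(f-f(\dagger))^2d\mu,\qquad\bar\gamma^0=\beta/\Lambda\text{ on }S,\qquad\bar\gamma^0(\dagger)\ge\mu(\dagger).
\]
Let $\chi:[0,1]\to[0,1]$ be smooth, equal to $0$ on $[0,1/4]$ and to $1$ on $[1/2,1]$. The kernel $\gamma=\chi(\mu(\dagger))\gamma^0+1-\chi(\mu(\dagger))$ satisfies Conditions \ref{A:elliptic} and \ref{A:smooth}. The process
\[
Y_t=X_t/\Lambda+(1-X_t(1)/\Lambda)\delta_\dagger
\]
solves \eqref{E:FV} for this kernel up to $\sigma$. By (F3), it agrees up to $\sigma$ with a copy of the unique solution in Theorem \ref{T:Main}. This proves (a).

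\subsection{Super-Brownian motion}
We first confine the support, following Iscoe (1988). Let $\beta_0=\inf\beta$ and define
\[
v(x)=\frac{16(d+6)r^2}{\beta_0(r^2-|x|^2)^2}\quad\text{for }|x|<r,\qquad v(x)=\infty\quad\text{otherwise}.
\]
Differentiation gives $0\le\Delta v\le\beta_0v^2/4$ in the ball. Let $F_n$ be smooth, concave and nondecreasing, with $F_n(s)=s$ on $[0,n]$ and $F_n$ constant on $[2n,\infty]$. Then $v_n=F_n(v)\in\CC$ and $\Delta v_n\le\beta_0v_n^2$. By It\^o's formula,
\[
\exp\Big(-X_t(v_n)-\frac{\beta_0}2\int_0^tX_s(v_n^2)\,ds\Big)
\]
is a bounded submartingale up to $\sigma$. Since $v_n\ge n$ outside the ball, letting $n\to\infty$ shows that $\int_0^\sigma X_s(|x|>r)ds=0$ with probability at least $e^{-m(v)}$. The integrand is lower semicontinuous in $s$. Thus $\zeta=\inf\{t:X_t(|x|>r)>0\}$ satisfies $\BP(\zeta<\sigma)\le1-e^{-m(v)}$.

Take $\phi\in C_c(\R^d;[0,1])$ with $\phi=1$ on $\{|x|\le r\}$. The rate $\phi(x)\beta(\phi\mu,x)+1-\phi(x)$ is positive and $C^2$ on the one-point compactification, and $X$ solves the problem with this rate up to $\sigma\wedge\zeta$. By the preceding construction and (F3), the law of $X_{\cdot\wedge\sigma}$ is within total variation distance $1-e^{-m(v)}$ of a law that does not depend on the choice of $X$. Since $m(v)\to0$ as $r\to\infty$, (b) follows.

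\section{Proof of Theorem \ref{T:Main}}\label{S:Proof}

We replace $\gamma$ by a polynomial kernel and solve the resulting backward equation up to a small error. An energy estimate then controls the effect of the replacement along an arbitrary solution of \eqref{E:FV}.

The centered derivatives of a polynomial $u$ are $u_0=u$ and
\[
u_k(\mu;z_1,\dots,z_k)=\partial_{s_1}\cdots\partial_{s_k}\,u\Big(\mu+\sum_is_i(\delta_{z_i}-\mu)\Big)\Big|_{s=0}.
\]
They are symmetric, have $\mu$-mean zero in each variable, and vanish for large $k$. A \emph{polynomial kernel} is a kernel $h(\mu;x,y)=\int p(x,y,\cdot)\,d\mu^{\otimes n}$ with $p$ continuous. Its centered derivatives in $\mu$ are denoted by $h_j$. Consider the bounds
\begin{equation}\label{E:size}
\sup_{\mu,x,y}\|h_j(\mu;x,y;\cdot)\|_{L^2(\mu^{\otimes j})}\le K\,j!\,\rho^{-(j-2)^+},\qquad j\ge0 .
\end{equation}
Fix $c_0$, a constant $K\ge c_0$ and a modulus of continuity $\omega$. A polynomial kernel $\gamma$ is \emph{admissible with radius} $\rho\in(0,1]$ if
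\begin{itemize}
\item it satisfies Condition \ref{A:elliptic} and \eqref{E:size}, and $|\gamma_1|\le K$;
\item the functions $\gamma(\mu;\cdot,y)$ and $\gamma_1(\mu;x,y;\cdot)$ have modulus $\omega$.
\end{itemize}
These kernels form a convex set that contains the constant $c_0$. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{L:approx}
Under Conditions \ref{A:elliptic} and \ref{A:smooth}, one can choose $K$ and $\omega$ so that there are admissible kernels $\gamma^N$ with radius $(2N)^{-1/2}$ and $N\|\gamma^N-\gamma\|_\infty\to0$.
\end{lemma}

Section \ref{S:Norm} defines, for $0<\theta\le1$, a nonnegative bilinear form $\II_\theta(u,v)(\mu)$ and a dissipation $\DD_\theta(u)(\mu)\ge0$ on polynomials. For now we need only that $\II_\theta(u)\ge u^2$, that $\II_\theta(u)$ increases with $\theta$, and that it is a cylinder function when $u$ is a test polynomial. Put $\|u\|_\theta=\sup\II_\theta(u)^{1/2}$, where the supremum is over $\mu$, and also over $t\le T$ if $u$ depends on time. From now on, $C$ denotes constants that depend only on $S,A,\CC,c_0,K$ and $\omega$.

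\begin{theorem}\label{T:Energy}
There is $\theta_0\in(0,1]$, depending only on these data, with the following property. Let $\gamma$ be admissible with radius $\rho$, let $\theta\le\min(\theta_0,\rho/2)$, and let $u,v$ be test polynomials. Then, everywhere on $\PP$,
\begin{equation}\label{E:energy}
L\,\II_\theta(u)-2\II_\theta(u,Lu)\ge\tfrac1{10}\DD_\theta(u).
\end{equation}
For every kernel $h$,
\begin{equation}\label{E:rough}
|Q_hu|\le C\theta^{-2}\|h\|_\infty\DD_\theta(u)^{1/2},\qquad
|Q_h\II_\theta(u)|\le C\theta^{-2}\|h\|_\infty\big(u^2+\DD_\theta(u)\big).
\end{equation}
For every polynomial kernel $h$ that satisfies \eqref{E:size},
\begin{equation}\label{E:mixed}
|\II_\theta(u,Q_hv)|\le C\theta^{-2}\big(u^2+\DD_\theta(u)\big)^{1/2}\DD_\theta(v)^{1/2}.
\end{equation}
\end{theorem}

\begin{theorem}\label{T:Solve}
Let $\gamma$ be admissible with radius $\rho$, and let $2\theta\le\min(\theta_0,\rho/2)$. For every source $g$ and every $\eta>0$, there is $u\in\UU$ with $u(0)=0$ and $\|(\partial_t-L)u-g\|_\theta\le\eta$.
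\end{theorem}

These theorems are proved in Sections \ref{S:Energy} and \ref{S:Solve}. We use them now to finish the argument.

Let $\gamma$ be as in Theorem \ref{T:Main}, and let $F$ be a test polynomial. For large $N$, put
\[
L^N=\genA+Q_{\gamma^N},\qquad h=\gamma-\gamma^N,\qquad\theta=\tfrac14(2N)^{-1/2}.
\]
Then $L=L^N+Q_h$, and $\varepsilon_N=\theta^{-2}\|h\|_\infty\to0$ by Lemma \ref{L:approx}. Apply Theorem \ref{T:Solve} to $\gamma^N$ with the source $L^NF$, and add $F$ to the result. This gives $u\in\UU$ with
\[
u(0)=F,\qquad\|(\partial_t-L^N)u\|_\theta\le1/N .
\]
Let $\Phi=\II_\theta(u)$ and $\DD=\DD_\theta(u)$. By \eqref{E:energy} for $\gamma^N$, \eqref{E:rough} and the Cauchy--Schwarz inequality, for large $N$,
\[
(\partial_t-L)\Phi\le-\tfrac1{10}\DD+\Phi+1+C\varepsilon_N(\Phi+\DD)\le-\tfrac1{20}\DD+2\Phi+1 .
\]
Let $X$ be any solution of \eqref{E:FV}. It\^o's formula for $e^{2t}\Phi(T-t,X_t)$ yields
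\[
\BE\int_0^T\DD(T-t,X_t)\,dt\le20e^{2T}\big(\sup\II_1(F)+T\big).
\]
The right side does not depend on $N$. It\^o's formula for $u(T-t,X_t)$ and the first bound in \eqref{E:rough} now give
\[
|\BE F(X_T)-\BE u(T,X_0)|\le\frac TN+\BE\int_0^T|Q_hu|(T-t,X_t)\,dt\le\frac TN+C_{F,T}\,\varepsilon_N\longrightarrow0 .
\]
The function $u$ does not depend on $X$. Hence the law of $X_0$ determines that of $X_T$, and (F2) gives uniqueness and the Markov property. The last estimate also shows that $\mu\mapsto\BE_\mu F(X_T)$ is a uniform limit of continuous functions, which gives the Feller property. Existence was shown in Section \ref{S:Known}. \qed

\section{The weighted Sobolev norm}\label{S:Norm}

Let $\psi_1,\dots,\psi_n\in\CC$ satisfy $\sum_j\psi_j=1$ and $\psi_j\ge\epsilon>0$. For $\mu\in\PP$ define
\[
\pi_jf=\frac{\mu(\psi_jf)}{\mu(\psi_j)},\qquad\Pi f=\sum_j\psi_j\,\pi_jf,\qquad R=1-\Pi,
\]
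and
\[
G_\mu(f,g)=\mu(g\,Rf)=\mu(fg)-\sum_j\frac{\mu(\psi_jf)\mu(\psi_jg)}{\mu(\psi_j)} .
\]
Then
\begin{equation}\label{E:G}
G_\mu(f)=\sum_j\min_{c\in\R}\mu\big(\psi_j(f-c)^2\big),\qquad\epsilon\Var_\mu(f)\le G_\mu(f)\le\Var_\mu(f).
\end{equation}
In particular, $R$ is self-adjoint on $L^2(\mu)$, with $0\le R\le1$ and $R1=0$. The interaction will enter the energy estimate through
\[
\kappa(z,y)=\gamma(\mu;z,y)+\int\gamma_1(\mu;x,y;z)\,\mu(dx).
\]

\begin{lemma}\label{L:partition}
The $\psi_j$ can be chosen so that, for all admissible $\gamma$ of any radius and all $\mu$, $y$ and $f$,
\[
G_\mu(\kappa(\cdot,y))^{1/2}\le c_0/50,\qquad\mu\big(\bar\gamma(Rf)^2\big)\le1.1\,\EE^\gamma_\mu(f).
\]
\end{lemma}

\begin{proof}
The functions $\gamma(\cdot,y)$, $\kappa(\cdot,y)$ and $\phi=\bar\gamma^{1/2}$ form a bounded equicontinuous family. Given $\eta>0$, we can therefore find $\psi_j$ and points $x_j$ such that every $g$ in this family satisfies
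\[
\sum_j\psi_j(x)|g(x)-g(x_j)|^2\le\eta^2\qquad\text{for all }x\in S .
\]
To do so, take a partition of unity subordinate to small balls, mix in a small multiple of the uniform partition, and approximate by elements of $\CC$ while preserving the sum. By \eqref{E:G}, $G_\mu(g)\le\eta^2$. This gives the first claim if $\eta\le c_0/50$.

For the second claim assume $\mu(f)=0$, and write $\|\cdot\|$ for the norm of $L^2(\mu)$. We have $\Pi=V^*V$, where $Vf=(\pi_jf)_j$ is a contraction into $\R^n$ with weights $\mu(\psi_j)$. By Jensen's inequality, $V(\phi f)$ is within $\eta\|f\|$ of $(\phi(x_j)\pi_jf)_j$. Hence the commutator of $\Pi$ with multiplication by $\phi$ has norm at most $2\eta$. Since $\Pi R\ge0$, it follows that
\[
\mu(\bar\gamma\,\Pi f\,Rf)\ge\mu\big(\Pi(\phi f)\,R(\phi f)\big)-4\eta\sqrt K\|f\|^2\ge-4\eta\sqrt K\|f\|^2 .
\]
Also $|\int\gamma(x,y)Rf(y)\mu(dy)|=|G_\mu(\gamma(x,\cdot),f)|\le\eta\|f\|$. Therefore
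\begin{align*}
\EE^\gamma_\mu(f)&\ge2\EE^\gamma_\mu(f,Rf)-\EE^\gamma_\mu(Rf)\\
&\ge\mu\big(\bar\gamma(Rf)^2\big)+2\mu(\bar\gamma\,\Pi f\,Rf)-3\eta\|f\|^2
\ge\mu\big(\bar\gamma(Rf)^2\big)-(3+8\sqrt K)\eta\|f\|^2 .
\end{align*}
Use $\|f\|^2\le\EE^\gamma_\mu(f)/c_0$ and take $\eta$ small.
\end{proof}

Fix this partition. Let $H=H_\mu$ be $L^2(\mu)$ modulo constants, with inner product $G_\mu$. Write $\la\cdot,\cdot\ra$ and $|\cdot|$ for the inner product and norm of any tensor power of $H$. A function that does not depend on one of its variables is zero in $H^{\otimes k}$. Define
\[
w_k=\frac{\theta^{2k}}{((k+1)!)^2},\qquad I_k=|u_k|^2,\qquad\II_\theta(u,v)=\sum_{k\ge0}w_k\la u_k,v_k\ra .
\]
All such sums are finite, because $u$ and $v$ are polynomials.

When we display only one or two variables of $u_k$, we regard it as a function with values in $H^{\otimes(k-1)}$ or $H^{\otimes(k-2)}$. The symbol $\|\cdot\|_2$ is then the $L^2$ norm in the displayed variables. Linear operators, bilinear forms and quadratic inequalities extend to Hilbert-valued functions coordinate by coordinate. For a kernel $h$, put
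\[
E_k^h=\EE^h_\mu(u_k(\cdot)),\qquad J_k^h=\int\bar h(x)|u_k(x,x)|^2\mu(dx),\qquad Z_k^h=\int\bar h(x)\la Ru_k(x),u_{k+1}(x,x)\ra\mu(dx),
\]
with $E_0^h=J_0^h=J_1^h=Z_0^h=0$. The superscript is omitted when $h$ is the admissible kernel $\gamma$ under consideration. The quantities $E_{k+1}$, $Z_k$ and $J_k$ correspond to the three terms on the right of \eqref{E:model}. The dissipation is
\[
\DD_\theta(u)=\sum_{k\ge1}(a_k^2+b_k^2),\qquad a_k=(w_{k-1}E_k)^{1/2},\qquad b_k=\big(k(k-1)w_kJ_k\big)^{1/2}.
\]
We also set $a_0=|u|/\theta$.

Since $u_k$ is centered, \eqref{E:G} and Condition \ref{A:elliptic} give, for $k\ge1$,
\begin{equation}\label{E:compare}
I_k\le E_k/c_0,\qquad\|u_k\|_2^2\le CE_k,
\end{equation}
whether one or two variables are displayed. Consequently,
\begin{equation}\label{E:hterms}
|E^h_k|\le C\|h\|_\infty E_k,\qquad|J^h_k|\le C\|h\|_\infty J_k,\qquad|Z_k^h|\le C\|h\|_\infty\sqrt{E_kJ_{k+1}} .
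\end{equation}
The weights are chosen so that
\begin{equation}\label{E:critical}
kw_k\sqrt{E_kJ_{k+1}}=\Big(\frac{k(k+2)^2}{(k+1)^3}\Big)^{1/2}a_kb_{k+1}\le\sqrt{5/4}\;a_kb_{k+1}.
\end{equation}
Lower-order terms will be bounded by $\RR_k=k\sqrt{E_kE_{k+1}}+k^2E_k+k(k-1)\sqrt{E_kJ_k}$, which satisfies
\begin{equation}\label{E:lower}
\sum_kw_k\RR_k\le\theta\sum_{k\ge1}a_k(a_{k+1}+a_k+b_k)\le C\theta\,\DD_\theta(u).
\end{equation}

\section{The energy estimate}\label{S:Energy}

Fix an admissible $\gamma$, test polynomials $u$ and $v$, and $\mu\in\PP$. We treat the motion, the action of $Q$ on $I_k$, and the derivatives of $Qu$ separately. We then combine the three estimates.

\begin{lemma}\label{L:motion}
We have $\genA I_k-2\la u_k,(\genA u)_k\ra\ge-CkI_k$.
\end{lemma}

\begin{proof}
Let $s\le1$ and $\nu=\mu P_s$. We claim that $G_\mu(P_sf)\le(1+Cs)G_\nu(f)$. We may assume that $\nu(f)=0$ and $\nu(f^2)=1$, so that $G_\nu(f)\ge\epsilon$. Put
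\[
e_j=\nu(\psi_jf)/\nu(\psi_j),\qquad p=\sum_je_j\psi_j,\qquad q=\sum_je_j^2\psi_j-p^2 .
\]
Then $p,q\in\CC$ and $\|Ap\|_\infty+\|Aq\|_\infty\le C$. By \eqref{E:G},
\[
G_\nu(f)=\nu((f-p)^2)+\nu(q),\qquad G_\mu(P_sf)\le\mu((P_sf-p)^2)+\mu(q).
\]
Jensen's inequality gives $\|P_sf-p\|_{L^2(\mu)}\le\|f-p\|_{L^2(\nu)}+Cs$. Also $|\mu(q)-\nu(q)|\le Cs$. The claim follows.

The $k$-th centered derivative of $\mu\mapsto u(\mu P_s)$ is $P_s^{\otimes k}u_k(\nu)$. By the claim, its squared norm in $H_\mu^{\otimes k}$ is at most $(1+Cs)^kI_k(\mu P_s)$. Equality holds at $s=0$, and differentiating there proves the lemma.
\end{proof}

In the next two lemmas, extend each polynomial to signed measures $\nu$ by evaluating it at $\nu+(1-\nu(1))\mu$. Its derivatives at $\mu$ in the directions $\delta_{z_i}$ are then the centered ones. At any $\nu\in\PP$, the derivatives of any polynomial extension agree with the centered ones as elements of $H_\nu^{\otimes k}$. Put
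\[
U_k^v(x,y)=\tfrac12v_{k+2}(x,x)+\tfrac12v_{k+2}(y,y)-v_{k+2}(x,y),\qquad W_{k,0}^{h,v}=\iint h\,U_k^v\,d\mu^{\otimes2}.
\]

\begin{lemma}\label{L:product}
For every kernel $h$ and every $k\ge0$,
\[
\big|Q_hI_k-2\la u_k,W^{h,u}_{k,0}\ra-2E^h_{k+1}-4kZ^h_k-k(k-1)J^h_k\big|\le C\|h\|_\infty\RR_k .
\]
\end{lemma}

\begin{proof}
Write $\partial=\partial_{xy}$. Differentiating the formula for $G_\mu$ gives $\partial G=B_x-B_y$, where
\[
B_x(f,g)=\sum_j\psi_j(x)(f(x)-\pi_jf)(g(x)-\pi_jg).
\]
A second differentiation gives
\[
\partial^2G(f)=-2\sum_j\mu(\psi_j)^{-1}\big|\psi_j(x)(f(x)-\pi_jf)-\psi_j(y)(f(y)-\pi_jf)\big|^2 .
\]
Note that $|\pi_jf|\le\epsilon^{-1/2}\|f\|_2$. By the product rule and symmetry,
\[
\partial^2I_k=2\la u_k,\partial^2u_k\ra+2|\partial u_k|^2+4k\,\partial G(u_k,\partial u_k)+k(k-1)(\partial G)^{\otimes2}(u_k)+k\,\partial^2G(u_k).
\]
Here $\partial u_k=u_{k+1}(x)-u_{k+1}(y)$ and $\partial^2u_k=2U^u_k(x,y)$. Integrate against $\frac12h\,d\mu^{\otimes2}$. The first two terms give $2\la u_k,W^{h,u}_{k,0}\ra+2E^h_{k+1}$. By \eqref{E:compare}, the last term gives at most $Ck\|h\|_\infty E_k$ in absolute value.

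For the third term, let $f=u_k(\cdot)$ and $F=u_{k+1}(\cdot,\cdot)$. By the symmetry of $h$, its contribution is
\[
4k\iint h(x,y)\,B_x\big(f,F(\cdot,x)-F(\cdot,y)\big)\,\mu(dx)\mu(dy).
\]
Now $B_x(f,g)=\la Rf(x),g(x)\ra-\sum_j\psi_j(x)\la f(x)-\pi_jf,\pi_jg\ra$. The part that contains $F(x,x)$ is $4kZ^h_k$. The other parts are bounded by $Ck\|h\|_\infty\|f\|_2\|F\|_2\le Ck\|h\|_\infty\sqrt{E_kE_{k+1}}$.

For the fourth term, let $F=u_k(\cdot,\cdot)$. Its contribution is
\[
k(k-1)\iint h(x,y)\,(B_x\otimes B_x-B_x\otimes B_y)(F)\,\mu(dx)\mu(dy).
\]
We have $(B_x\otimes B_y)(F)=\sum_{i,j}\psi_i(x)\psi_j(y)|F(x,y)-r_{ij}(x,y)|^2$, where
\[
|r_{ij}(x,y)|\le C\big(\|F(x,\cdot)\|_2+\|F(y,\cdot)\|_2+\|F\|_2\big)
\]
for all $x,y$, including $x=y$. Expanding the square shows that the double integral differs from $J^h_k$ by at most $C\|h\|_\infty(\sqrt{E_kJ_k}+E_k)$.
\end{proof}

\begin{lemma}\label{L:Leibniz}
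Let $h$ be a polynomial kernel that satisfies \eqref{E:size}. In $H^{\otimes k}$, the derivative $(Q_hv)_k$ is the symmetrization of a sum $\sum_{j=0}^k\binom kjW^{h,v}_{k,j}$ whose terms satisfy
\begin{equation}\label{E:W}
|W^{h,v}_{k,j}|\le4K\,j!\,\rho^{-(j-2)^+}\|U^v_{k-j}\|_2 .
\end{equation}
With $l=k-j+2$, we have
\begin{equation}\label{E:Wsum}
w_k\binom kj|\la u_k,W^{h,v}_{k,j}\ra|\le CK\theta^{j-1}\rho^{-(j-2)^+}a_k(u)\big(a_l(v)+b_l(v)\big).
\end{equation}
For $j=0$, both bounds hold for any kernel $h$, with $\|h\|_\infty$ in place of $K$. Finally, for $k\ge1$,
\begin{equation}\label{E:first}
|\la u_k,W^{\gamma,u}_{k,1}\ra-Z_k|\le\tfrac1{50}\sqrt{E_kJ_{k+1}}+C\sqrt{E_kE_{k+1}} .
\end{equation}
\end{lemma}

\begin{proof}
Apply Leibniz's rule to $Q_hv=\frac12\iint\partial_{xy}^2v\;h\,d\mu^{\otimes2}$. Let $W_{k,j}^{h,v}$ be the term in which the first $j$ derivatives fall on $h\,\mu^{\otimes2}$. With $U=U^v_{k-j}$ and $z=(z_1,\dots,z_j)$, it equals
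\[
\iint h_j(x,y;z)U(x,y)\,d\mu^{\otimes2}+2\sum_i\int h_{j-1}(z_i,y;z^{i})U(z_i,y)\mu(dy)+\sum_{i\ne i'}h_{j-2}(z_i,z_{i'};z^{ii'})U(z_i,z_{i'}).
\]
The superscripts on $z$ mark omitted variables. Since $G_\mu(f)\le\mu(f^2)$, we may estimate this expression in $L^2(\mu^{\otimes j};H^{\otimes(k-j)})$. Then \eqref{E:size} gives \eqref{E:W}.

By \eqref{E:compare} and the definitions of $a_k$ and $b_k$,
\[
|u_k|\le Ck!\,\theta^{1-k}a_k(u),\qquad\|U^v_{l-2}\|_2\le Cl!\,\theta^{-l}\big(a_l(v)+b_l(v)\big).
\]
These bounds imply \eqref{E:Wsum}, because
\[
w_k\binom kj\,j!\,k!\,l!\,\theta^{1-k-l}=\frac{l(l-1)}{(k+1)^2}\,\theta^{j-1}\le2\theta^{j-1}.
\]

For $j=1$ and $F=u_{k+1}(\cdot,\cdot)$, the formula above reads
\[
W^{\gamma,u}_{k,1}(z)=\bar\gamma(z)F(z,z)+\int\kappa(z,y)F(y,y)\mu(dy)+W'(z),\qquad\|W'\|_2\le3K\|F\|_2 .
\]
Pair this with $u_k$. The first term gives $Z_k$. By Lemma \ref{L:partition}, the second gives at most $I_k^{1/2}(c_0/50)(J_{k+1}/c_0)^{1/2}$ in absolute value. Now \eqref{E:first} follows from \eqref{E:compare}.
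\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Energy}]
Lemma \ref{L:partition} gives $|Z_k|\le\sqrt{1.1\,E_kJ_{k+1}}$. Combine the three lemmas, with $h=\gamma$ and $v=u$. The terms with $j=0$ cancel, and $Z_k$ is left with the coefficient $4k-2k=2k$. We obtain
\begin{align*}
LI_k-2\la u_k,(Lu)_k\ra\ge{}&2E_{k+1}+k(k-1)J_k-2k\big(\sqrt{1.1}+\tfrac1{50}\big)\sqrt{E_kJ_{k+1}}\\
&-C\RR_k-2\sum_{j=2}^k\binom kj|\la u_k,W^{\gamma,u}_{k,j}\ra| .
\end{align*}
Multiply by $w_k$ and sum over $k$. Since $\theta\le\rho/2$, we have $\sum_{j\ge2}\theta^{j-1}\rho^{2-j}\le2\theta$. By \eqref{E:lower}, \eqref{E:Wsum} and the Cauchy--Schwarz inequality, the second line contributes at least $-C\theta\DD_\theta(u)$.

For the first line, use \eqref{E:critical} and $(\sqrt{1.1}+\frac1{50})\sqrt{5/4}<1.2$. Its contribution is at least
\[
\sum_{k\ge1}\big(2a_k^2+b_{k+1}^2-2.4\,a_kb_{k+1}\big)\ge\tfrac15\DD_\theta(u),
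\]
because $2.4\,ab\le1.8\,a^2+0.8\,b^2$ and $b_1=0$. Choosing $C\theta_0\le1/10$ proves \eqref{E:energy}.

Summing \eqref{E:Wsum} over all $j$ and $k$, and recalling that $a_0=|u|/\theta$, gives \eqref{E:mixed}. The first bound in \eqref{E:rough} follows from $|Q_hu|\le\|h\|_\infty\|U_0^u\|_2$. For the second, sum the estimate of Lemma \ref{L:product} with the weights $w_k$. Then use \eqref{E:Wsum} with $j=0$, together with \eqref{E:hterms}--\eqref{E:lower}.
\end{proof}

\section{Approximate solutions of the backward equation}\label{S:Solve}

We deform the constant kernel into $\gamma$ in finitely many steps. Every function used along the way is a polynomial, so no regularity theory is needed. The first lemma shows that $Q_h$ is bounded if an arbitrarily small loss in $\theta$ is allowed.

\begin{lemma}\label{L:loss}
Let $h$ be a polynomial kernel that satisfies \eqref{E:size}, and let $\theta'<\theta\le\rho/2$. Then $\|Q_hv\|_{\theta'}\le C_{\theta,\theta'}\|v\|_\theta$ for every test polynomial $v$.
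\end{lemma}

\begin{proof}
Normalize $\|v\|_\theta=1$, so that $|v_k|\le(k+1)!\,\theta^{-k}$ at every point of $\PP$. We need to bound $v_k$ on a diagonal. Fix $\mu$, $x$ and $k\ge2$. Put $\mu_s=(1-s)\mu+s\delta_x$, and regard $\varphi(s)=v_{k-2}(\mu_s)$ as an element of $H_\mu^{\otimes(k-2)}$. Then $\varphi^{(l)}(s)$ is $v_{k-2+l}(\mu_s)$ with $l$ variables integrated against $\delta_x-\mu$. In particular, $\varphi''(0)=v_k(x,x)$. By \eqref{E:G},
\[
G_{\mu_s}(f)\ge(1-s)G_\mu(f),\qquad G_{\mu_s}(f)\ge\epsilon s(1-s)(f(x)-\mu(f))^2 .
\]
Hence, for $0<s\le\tau=1/k$ and $2\le l\le5$,
\[
|\varphi^{(l)}(s)|\le Cs^{-l/2}(k+4)!\,\theta^{-k-3}.
\]
Insert this bound in Taylor's formula
\[
\varphi''(0)=\varphi''(\tau)-\tau\varphi^{(3)}(\tau)+\frac{\tau^2}2\varphi^{(4)}(\tau)-\int_0^\tau\frac{s^2}2\varphi^{(5)}(s)\,ds .
\]
The integral converges, and we get $|v_k(x,x)|\le Ck(k+4)!\,\theta^{-k-3}$. Thus $\|U^v_i\|_2\le C_\theta(i+1)^7\,i!\,\theta^{-i}$ for all $i\ge0$. By \eqref{E:W} and $\theta\le\rho/2$,
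\[
|(Q_hv)_k|\le C_\theta(k+1)^7\,k!\,\theta^{-k}.
\]
The lemma follows because $\sum_k(k+1)^{12}(\theta'/\theta)^{2k}<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Solve}]
Let $h=\gamma-c_0$, which satisfies \eqref{E:size}. For $\lambda\in[0,1]$ the kernel $c_0+\lambda h$ is admissible; denote its generator by $L_\lambda$. Call $(\lambda,\vartheta)$ \emph{solvable} if the conclusion of the theorem holds for $L_\lambda$ and $\|\cdot\|_\vartheta$. For $r\in C([0,T]\times S^n)$ we have $\|\hat r\|_\vartheta\le C_n\|r\|_\infty$, so $(0,2\theta)$ is solvable by Lemma \ref{L:constant}.

We claim that there is $s_0>0$, independent of $\lambda$, with the following property. If $(\lambda,\vartheta)$ is solvable, $\theta\le\vartheta'<\vartheta\le2\theta$ and $0<s\le\min(s_0,1-\lambda)$, then $(\lambda+s,\vartheta')$ is solvable. Finitely many applications of the claim show that $(1,\theta)$ is solvable, as required.

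To prove the claim, fix a source $g$ and $\eta\in(0,1)$. The operator $Q_h$ maps $\UU$ into sources. We can therefore choose successively $u^n\in\UU$ with $u^n(0)=0$ and
\[
(\partial_t-L_\lambda)u^0=g+r^0,\qquad(\partial_t-L_\lambda)u^n=sQ_hu^{n-1}+r^n\quad(n\ge1),\qquad\|r^n\|_\vartheta\le4^{-n}\eta .
\]
Put $\Phi=\sum_{n\le N}4^n\II_\vartheta(u^n)$ and $\Psi=\sum_{n\le N}4^n\DD_\vartheta(u^n)$. By \eqref{E:energy} and \eqref{E:mixed} for $L_\lambda$, and by the Cauchy--Schwarz inequality,
\[
(\partial_t-L_\lambda)\Phi\le-\tfrac1{10}\Psi+Cs\theta^{-2}(\Phi+\Psi)+2\Phi+\|g\|_\vartheta^2+2 .
\]
Choose $s_0$ so that $Cs_0\theta^{-2}\le1/10$. Then $(\partial_t-L_\lambda)\Phi\le3\Phi+\|g\|_\vartheta^2+2$ and $\Phi(0)=0$. The maximum principle gives
\[
\Phi\le Te^{3T}(\|g\|_\vartheta^2+2),
\]
uniformly in $N$. Hence $\|u^N\|_\vartheta=O(2^{-N})$, and $\|Q_hu^N\|_{\vartheta'}\to0$ by Lemma \ref{L:loss}. Finally, $u=\sum_{n\le N}u^n$ satisfies
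\[
(\partial_t-L_{\lambda+s})u-g=\sum_{n\le N}r^n-sQ_hu^N .
\]
For large $N$, the right side is at most $2\eta$ in the norm $\|\cdot\|_{\vartheta'}$. This proves the claim.
\end{proof}

\appendix
\section{Polynomial approximation of the rate}\label{app}

We prove Lemma \ref{L:approx} using Bernstein polynomials and the extrapolation of Butzer (1953). Let $\xi_0,\xi_1,\dots$ be independent with law $\mu$, and let $\hat\mu=N^{-1}\sum_{i=1}^N\delta_{\xi_i}$. Suppressing $(x,y)$, put
\[
\Gamma(\xi_1,\dots,\xi_N)=\gamma(\hat\mu),\qquad B_N\gamma(\mu)=\BE\,\Gamma(\xi_1,\dots,\xi_N).
\]
This is a polynomial kernel with the same bound and the same modulus of continuity in $x$ as $\gamma$. The difference $(B_N\gamma)_1(z)-(B_N\gamma)_1(z')$ is an average of $D\gamma(\nu;z)-D\gamma(\nu;z')$ over measures $\nu$. So the centered derivatives $(B_N\gamma)_1$ are uniformly bounded and equicontinuous.

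For higher derivatives we use the Hoeffding decomposition. Let $\BE_i$ integrate the $i$-th variable against $\mu$, and put $\Gamma^{(j)}=\prod_{i\le j}(1-\BE_i)\prod_{i>j}\BE_i\,\Gamma$. Then $(B_N\gamma)_j=\frac{N!}{(N-j)!}\Gamma^{(j)}$ for $j\le N$, and the higher derivatives vanish. The function $(1-\BE_1)(1-\BE_2)\Gamma$ is bounded by $4\|D^2\gamma\|_\infty N^{-2}$. It is an orthogonal sum that contains $\binom{N-2}{j-2}$ copies of $\Gamma^{(j)}$, in different sets of variables. Thus, for $j\ge2$,
\[
\|(B_N\gamma)_j\|^2_{L^2(\mu^{\otimes j})}\le16\|D^2\gamma\|_\infty^2\,(j-2)!\,N^{j-2}.
\]

To expand the bias, we use the resampling argument of Chassagneux, Szpruch and Tse (2022). Put $\mu_s=\mu+s(\hat\mu-\mu)$ and $\mu_{s,r}=\mu_s+rsN^{-1}(\delta_{\xi_0}-\delta_{\xi_1})$. Exchanging $\xi_0$ and $\xi_1$ in the first term below gives
\begin{align*}
B_N\gamma(\mu)-\gamma(\mu)&=\int_0^1\BE\big[D\gamma(\mu_s;\xi_1)-D\gamma(\mu_s;\xi_0)\big]ds\\
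&=\frac1N\int_0^1\!\!\int_0^1s\,\BE\big[D^2\gamma(\mu_{s,r};\xi_0,\xi_0)-D^2\gamma(\mu_{s,r};\xi_0,\xi_1)\big]dr\,ds .
\end{align*}
Here $\mu_{s,r}\to\mu$ in probability, uniformly in $\mu,s,r$, and $D^2\gamma$ is uniformly continuous. Hence $N(B_N\gamma-\gamma)$ converges uniformly. It follows that
\[
\eta_N=\|2B_{2N}\gamma-B_N\gamma-\gamma\|_\infty=o(1/N).
\]
Set $\gamma^N=2B_{2N}\gamma-B_N\gamma+\eta_N$. Then $\gamma\le\gamma^N\le\gamma+2\eta_N$, so $\gamma^N$ inherits Condition \ref{A:elliptic} with the same $c_0$. By the derivative bounds above, $\gamma^N$ is admissible with radius $(2N)^{-1/2}$, for $K$ and $\omega$ independent of $N$. \qed

\end{document}
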